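# Fourier–Mukai duality over the whole Hitchin base

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rank and all degrees coprime to it, we show that the Poincaré bundle of the Hitchin system extends to a maximal Cohen–Macaulay sheaf over the whole Hitchin base, and that this sheaf gives a derived equivalence. We deduce the twisted derived equivalence between the $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ Higgs moduli spaces. In particular, Fourier–Mukai duality for compactified Prym varieties holds for all spectral curves, including the non-reduced ones.

## 1. Results

Let $X$ be a smooth projective complex curve of genus $g\ge2$ with canonical bundle $\omega$, and let $\pi:S=T^*X\to X$. Fix $n\ge2$ and integers $d,e$ coprime to $n$. Let $M$ and $M'$ be the moduli spaces of stable Higgs bundles of rank $n$ and degrees $d$ and $e$. Both map to the Hitchin base
$$B=\bigoplus_{i=1}^nH^0(\omega^i),\qquad N:=\dim B=n^2(g-1)+1 .$$
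A Higgs bundle over $\beta\in B$ is the direct image of a sheaf on the spectral curve $C_\beta\subset S$. Choose universal families on $M$ and $M'$, with spectral sheaves $G$ and $F$.

Put $W=M\times_BM'$. Let $j:W^\circ\to W$ be the open set where the curve is reduced and both $G$ and $F$ are invertible. The *Poincaré sheaf* is $P=j_*\langle G,F\rangle$, where
$$\langle G,F\rangle=\det R\Gamma(G\otimes F)\otimes\det R\Gamma(G)^{-1}\otimes\det R\Gamma(F)^{-1}\otimes\det R\Gamma(\mathcal O)\tag{1}$$
is the Deligne pairing. We abbreviate Cohen–Macaulay to CM.

**Theorem A.** *The sheaf $P$ is maximal CM on $W$ and flat over both factors. It is the kernel of an equivalence*
$$\Phi:D^b(M)\xrightarrow{\sim}D^b(M').$$
*It remains the kernel of an equivalence after any finite type base change $B'\to B$.*

Let $\check M\subset M$ and $\check M'\subset M'$ be the loci of trace-free Higgs bundles with fixed determinant. They lie over $B_0=\bigoplus_{i\ge2}H^0(\omega^i)$. Put $\Gamma=\operatorname{Pic}^0(X)[n]$. Let $\alpha$ be the Hausel–Thaddeus gerbe on $[\check M'/\Gamma]$, that is, the gerbe of lifts to a vector bundle of the universal projective bundle at a point $x\in X$.

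**Theorem B.** *The restriction of $P$ gives a $B_0$-linear equivalence*
$$D^b(\check M)\xrightarrow{\sim}D^b([\check M'/\Gamma],\alpha^d).$$
*For every $\beta\in B_0$, including $\beta=0$, it gives an equivalence of compactified Prym varieties*
$$D^b(\check M_\beta)\xrightarrow{\sim}D^b([\check M'_\beta/\Gamma],\alpha^d).$$

### Previous results

- Duality for smooth spectral curves is due to Hausel–Thaddeus [HT] and Donagi–Pantev [DP].
- For compactified Jacobians, Arinkin [A] treated integral planar curves and Melo–Rapagnetta–Viviani [MRV] treated reduced ones.
- Franco–Hanson–Ruano [FHR] gave the Prym version for reduced curves. Groechenig–Shen [GS] proved the relative twisted version over the locus of integral curves, and recorded the global equivalence as an expectation. Yu [Y] treated étale double covers of integral curves.
- Toda proved the Dolbeault Langlands conjecture of Pădurariu–Toda [PT] for $\mathrm{GL}_2$ over reduced spectral curves [T1], and for groups of type A over spectral curves with type A singularities [T2].
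- For non-reduced curves, Li [Li] constructed a Poincaré sheaf in rank two. An equivalence over the whole base is announced in [T3] for $L$-twisted $\mathrm{GL}_2$-Higgs bundles with $\deg L>2g$.

Theorems A and B remove every restriction on the spectral curve, in every rank, for the usual $\omega$-valued Higgs fields. To my knowledge, both the CM property and the equivalences were open in this generality. We do not treat degrees that are not coprime to $n$, or covers of $X$ that are not spectral curves.

### Method

We run Laumon's construction of automorphic sheaves [La, FGV] with Hodge modules twisted by an $n$-th root of a determinant. Coprimality makes all the extensions in that construction automatically clean. Saito's theory then gives the CM property at the $\mathbb G_m$-fixed points of $M$, and semicontinuity gives it everywhere (§§3–5).

The use of Hodge theory to pass to the classical limit is advocated in [DP, DPS]. Ginzburg [Gi] applied Saito's CM theorem to the Harish-Chandra module, which is the local model of our first kernel.

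In §6, a support estimate in the style of [A] proves the equivalence up to an extra direct summand. A first-order deformation argument then shows that this summand vanishes.

## 2. Results used

### The Hitchin system

**(H1)** The variety $M$ is smooth, connected and quasi-projective of dimension $2N$, with an exact symplectic form $\sigma$. The map $M\to B$ is projective and flat. The limit $\lim_{t\to0}(E,t\varphi)$ exists for every $(E,\varphi)\in M$.

**(H2)** [MRV] If $C_\beta$ is reduced, then $M_\beta$ is a fine compactified Jacobian. Line bundles are dense in it and form its smooth locus. Formula (1) defines a line bundle on the locus where at least one of $G,F$ is invertible. Its direct image $P_\beta$ on $M_\beta\times M'_\beta$ is maximal CM and is the kernel of an equivalence, with inverse kernel $P_\beta^\vee[N]$.

The normalization in [MRV] differs from ours only by translations, line bundles from the factors, and possibly dualization.

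The locus $B^{nr}$ of non-reduced curves satisfies
$$\operatorname{codim}_BB^{nr}\ge3.\tag{2}$$
Indeed, the polynomials divisible by the square of a polynomial of degree $m$ have codimension at least $3m^2(g-1)$ if $n=2m$, and at least $m(4n-5m)(g-1)-1$ if $n>2m$.

It follows that $W\setminus W^\circ$ has codimension at least two. Hence the complete intersection $W$ is normal and $P$ is reflexive.

**(H3)** A family of distinct integral projective curves of geometric genus $\gamma$ in $S$ has dimension at most $\gamma$. This is Severi's bound (see [DS]): the general tangent space embeds in the sections of the normal sheaf of the normalization modulo torsion, which is a subsheaf of its canonical bundle.

Fix $x\in X$. Let $\mathcal X\to X$ be the $\mu_n$-gerbe of $n$-th roots of $\mathcal O(x)$, with tautological root $R$. For a Higgs bundle $E$ on $X$, put $E^\flat=E\otimes R^{-d}$.

**(H4)** [Si] If $E\in M$ is $\mathbb G_m$-fixed, then $E^\flat$ is the associated graded of a polarized complex variation of Hodge structure on $\mathcal X$. Indeed, $E$ is a stable system of Hodge bundles, so its Hermitian–Yang–Mills connection is projectively flat. A suitable metric on $R^{-d}$ cancels the central curvature.

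### Hodge modules

We use Saito's mixed Hodge modules and their filtered left $\mathcal D$-modules [Sa]. A module with coefficients in $\mathbb Q(\mu_n)$ is a rational one with an action of that field. Its underlying $\mathcal D$-module means the summand on which the field acts through its inclusion in $\mathbb C$.

The following hold for direct summands $\mathcal K$ of filtered modules underlying rational or real mixed Hodge modules on a smooth variety $U$.

**(S1)** The sheaf $\operatorname{gr}\mathcal K$ on $T^*U$ is zero or CM of pure dimension $\dim U$.

**(S2)** Projective direct images are strict, so their cohomology commutes with $\operatorname{gr}$.

**(S3)** If a function $u$ vanishes on the support of $\mathcal K$, then $uF_p\mathcal K\subset F_{p-1}\mathcal K$.

Let $U=U_0\times\mathbb A^r$, with coordinates $t_i$ on $\mathbb A^r$, and let $\xi_i$ be the symbol of $\partial_{t_i}$. Call $\mathcal K$ *monodromic* if it is the filtered direct sum of the eigenspaces $\mathcal K^\chi$ of $\sum\partial_{t_i}t_i$. The eigenvalues $\chi$ are its *exponents*. For monodromic rational mixed Hodge modules, and hence for their summands, Chen and Dirks prove the following [CD, Theorems 1.1 and 1.4].

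**(CD1)** The Koszul complexes
$$\operatorname{gr}\mathcal K^\chi\xrightarrow{t}(\operatorname{gr}\mathcal K^{\chi+1})^r\to\cdots\to\operatorname{gr}\mathcal K^{\chi+r}\qquad(\chi>0),$$
$$\operatorname{gr}\mathcal K^{\chi+r}\to\cdots\to(\operatorname{gr}\mathcal K^{\chi+1})^r\xrightarrow{\xi}\operatorname{gr}\mathcal K^\chi\qquad(\chi<0)$$
are acyclic.

**(CD2)** The Fourier transform on a vector bundle $\mathcal E$, given by $t_i'=-\partial_{t_i}$ and $\partial_{t'_i}=t_i$, lifts functorially to monodromic mixed Hodge modules, with
$$F_p\operatorname{FL}(\mathcal K)^{r-\chi}=F_{p-\lceil\chi\rceil}\mathcal K^\chi .$$
Thus, forgetting the grading, $\operatorname{gr}\operatorname{FL}(\mathcal K)=\lambda_*\operatorname{gr}\mathcal K$. Here $\lambda:T^*\mathcal E\xrightarrow\sim T^*\mathcal E^\vee$ is given locally by $(t,\xi)\mapsto(-\xi,t)$.

A Hodge module on a smooth stack $Y$ means a compatible family on smooth charts $U\to Y$. Its associated graded is supported on $U\times_YT^*Y\subset T^*U$, where $T^*Y$ is the classical cotangent stack. Under a smooth map of charts, the associated graded changes by a flat pullback followed by a closed embedding. So supports and the CM property can be checked on any atlas.

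## 3. Kernels and their classical limits

Fix $\ell\ge1$. Let $Y$ be a smooth stack parametrizing coherent sheaves $V$ on $X$ with some extra data. Let $\widetilde Y\to Y$ be the gerbe of $n$-th roots of the line bundle $\delta=(\det V)_x$. From now on a *chart* is a smooth map $U\to\widetilde Y$ from a smooth variety.

A *kernel on $Y$* is an $\mathfrak S_\ell$-equivariant mixed Hodge module $\mathcal K$ on $\mathcal X^\ell\times\widetilde Y$ with coefficients in $\mathbb Q(\mu_n)$, subject to two conditions on its underlying $\mathcal D$-module:

- the inertia $\mu_n$ of each factor $\mathcal X$ acts by $\zeta^d$;
- the inertia $\mu_n$ of $\widetilde Y\to Y$ acts by $\zeta^{-d}$.

Let $\mathbb V$ be a flat bundle on $\mathcal X$ on which inertia acts by $\zeta^{-d}$. On a chart, $\mathcal K\otimes\mathbb V^{\boxtimes\ell}$ descends to $X^\ell\times U$. With $p$ the projection to $U$, put
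$$\mathcal K*\mathbb V=\big(p_+(\mathcal K\otimes\mathbb V^{\boxtimes\ell})\big)^{\mathfrak S_\ell}.$$
Call $\mathcal K$ *exact* if this is concentrated in degree zero for every such $\mathbb V$.

For a Higgs bundle $(E,\varphi)$ on $X$, put
$$Q(\mathcal K,E)=\Big(Rp_*\operatorname{Dol}\big(\operatorname{gr}\mathcal K\otimes(E^\flat)^{\boxtimes\ell}\big)\Big)^{\mathfrak S_\ell}.$$
Here $\operatorname{Dol}$ is the Koszul complex of the tensor product Higgs field along $X^\ell$, placed in degrees $-\ell,\dots,0$.

Let $G$ be the spectral sheaf of $E$. Up to a line bundle and the sign change on $S^\ell$, the complex $Q(\mathcal K,E)$ is the invariant part of the integral transform of $G^{\boxtimes\ell}$ by $\operatorname{gr}\mathcal K$. It is therefore a bounded coherent complex on $T^*U$. The universal Higgs bundle gives a bounded coherent complex $Q(\mathcal K)$ on $M\times T^*U$ whose derived fibres are the $Q(\mathcal K,E)$.

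**Lemma 1.** *If $\mathcal K$ is exact, then $Q(\mathcal K)$ is a CM sheaf, flat over $M$. Each $Q(\mathcal K,E)$ with $E\in M$ is zero or CM of pure dimension $\dim U$.*

*Proof.* Suppose first that $E$ is $\mathbb G_m$-fixed. Write $E^\flat=\operatorname{gr}\mathbb V$ by (H4). With the tensor product filtration, $\mathcal K\otimes\mathbb V^{\boxtimes\ell}$ is a summand of a real mixed Hodge module, obtained by adding the conjugate variation. By (S2) and exactness,
$$Q(\mathcal K,E)=\operatorname{gr}(\mathcal K*\mathbb V).$$
By (S1), this has the asserted form.

Call $(E,v)\in M\times T^*U$ *good* if, near $v$, the complex $Q(\mathcal K,E)$ is zero or is a CM sheaf of dimension $\dim U$ in degree zero. By Nakayama's lemma and the local flatness criterion, this is equivalent to saying that near $(E,v)$ the complex $Q(\mathcal K)$ is zero or an $M$-flat CM sheaf of codimension $\dim U$. So the good locus is open.

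Since $\operatorname{gr}\mathcal K$ is graded, the good locus is invariant under $((E,\varphi),v)\mapsto((E,t\varphi),tv)$. Every orbit has a limit as $t\to0$, and this limit is good by the first paragraph. Hence every point is good. ∎

**Lemma 2.** *Let $U=U_0\times\mathbb A^r$ be an affine chart on which $\mathcal K$ is monodromic with non-integral exponents. Suppose $Q=Q(\mathcal K,E)$ is a sheaf. Then no nonempty open and closed subset of $\operatorname{Supp}Q$ lies over $U_0\times\{0\}$.*

*Proof.* The eigenspace decomposition induces a grading $Q=\bigoplus Q^\chi$. Apply the derived functor defining $Q$ to the acyclic complexes of (CD1). We find that
$$t:Q^\chi\to(Q^{\chi+1})^r\text{ is injective for }\chi>0,\qquad \xi:(Q^{\chi+1})^r\to Q^\chi\text{ is surjective for }\chi<0.$$

A subset as in the statement gives a nonzero direct summand $Q'$, which is graded because $\mathbb G_m$ is connected. It is finitely generated over $\mathcal O(T^*U_0)[t,\xi]$. The $t_i$ act nilpotently on it and the $\xi_i$ lower the degree. So $Q'$ has a top degree $\chi$. Injectivity excludes $\chi>0$, surjectivity excludes $\chi<0$, and $\chi=0$ is excluded by hypothesis. ∎

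## 4. Laumon's construction with a twist

Tensoring by $\mathcal O(x)$ replaces $e$ by $e+n$ and changes $P$ by line bundles from the factors. So we may assume that
$$H^1(V(-D))=0\quad\text{for all }(V,\varphi)\in M'\text{ and all effective }D\text{ with }\deg D\le2.\tag{3}$$
Put $\ell=e+n(n-1)(g-1)$ and $A_k=\omega^{k-n}$. All sheaves of rank $k$ below have degree $\ell+\sum_{i=1}^k\deg A_i$. For $k=n$ this degree is $e$.

We use the following smooth stacks.

- $\mathcal C_k$ parametrizes coherent sheaves $V$ of rank $k$ with $H^1(V)=0$. This condition is equivalent to $\operatorname{Hom}(V,\omega)=0$, and it passes to quotients.
- $Y_k^+$ parametrizes coherent sheaves $V$ of rank $k$ with an injection $s:A_k\to V$. The open part where $V\in\mathcal C_k$ is $Y_k$.
- $\mathcal E_k\to\mathcal C_k$ is the vector bundle with fibre $\operatorname{Hom}(A_k,V)$.

By Serre duality, $\mathcal E_k^\vee$ has fibre $\operatorname{Ext}^1(V,A_{k+1})$. So there are open embeddings
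$$j_k:Y_k\subset\mathcal E_k,\qquad Y_{k+1}\subset\mathcal E_k^\vee\subset Y_{k+1}^+.$$
A trivialization of the fibre $\omega_x$ identifies the line bundles $\delta$ at successive stages. The *boundary* $\partial_k=\mathcal E_k\setminus Y_k$ consists of the pairs for which $s$ lands in the torsion of $V$.

The next lemma is the key use of coprimality.

**Lemma 3.** *Let $1\le k\le n-1$.*

*(a) We have $j_{k!}=j_{k*}$ on perverse sheaves on $\widetilde Y_k$, or on $\mathcal X^\ell\times\widetilde Y_k$, on which the inertia of $\widetilde Y_k\to Y_k$ acts by a faithful character. In particular $j_{k*}$ preserves their perversity.*

*(b) Every kernel on $\mathcal E_k$ is monodromic along the fibres of $\mathcal E_k\to\mathcal C_k$.*

*(c) Consider a point of $\partial_k$ whose torsion has length $m$. It lies in an affine chart $U_0\times\mathbb A^r$ on which every kernel is monodromic with non-integral exponents, and in which the boundary points with torsion of length at least $m$ form exactly $U_0\times\{0\}$.*

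*Proof.* (a) A boundary point is $V^0\oplus T$, with $V^0$ locally free, $T$ torsion and $s:A_k\to T$. Let $\tau\in\mathbb G_m$ act by $\tau^n$ on $V^0$, trivially on $T$, and by $\tau^k$ on the root of $\delta$. These are automorphisms of the point of $\widetilde{\mathcal E}_k$.

The connected group $\mathbb G_m$ acts trivially on the stalk of any constructible sheaf. But $\tau\in\mu_n$ acts as the inertia element $\tau^k$, and $n\nmid k$. So all boundary stalks of the direct image vanish.

(b) The automorphism $\tau^n$ of $V$, together with $\tau^k$ on the root, identifies $(V,s)$ with $(V,\tau^ns)$. So a kernel is equivariant for the $n$-th power of the scaling action.

(c) Consider the smooth stack of triples $(V^0,T,s_0)$, where $V^0$ is locally free of rank $k$ with $H^1(V^0)=0$, $T$ has length $m$, and $s_0:A_k\to T$. Here $\deg V^0$ is $m$ less than the degree fixed above. Add a root of $(\det V^0\otimes\det T)_x$, and take a small affine chart $U_0$ through the given point.

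Let $U$ parametrize extensions $0\to V^0\to V\to T\to0$ together with a lift $s$ of $s_0$. It is a vector bundle over $U_0$ with fibre $\operatorname{Ext}^1([A_k\to T],V^0)$, which is an extension of $\operatorname{Ext}^1(T,V^0)$ by $\operatorname{Hom}(A_k,V^0)$. We may assume this bundle is trivial. The map $U\to\widetilde{\mathcal E}_k$ is smooth, because the obstruction to deforming the quotient $V\to T$ lies in $\operatorname{Ext}^1(V^0,T)=0$.

Scaling $V^0$ as in (a) makes any kernel equivariant for the $n$-th power of the scaling action on $U$. The subgroup $\mu_n$ acts by $\tau^{\pm dk}$. So the exponents lie in $\pm dk/n+\mathbb Z$ and are not integers.

Finally, the torsion of $V$ injects into $T$. It has length at least $m$ and contains the image of $s$ exactly when the extension splits compatibly with $s$. This is the zero section. ∎

### The kernels

The stack $\mathcal C_0$ parametrizes torsion sheaves of length $\ell$. Put $I=X^\ell\times_{X^{(\ell)}}\mathcal C_0$. Let $\mathcal F$ be the smooth stack of torsion sheaves with a complete flag.

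The map $\mathcal F\to\mathcal C_0$ is locally the Grothendieck–Springer map, so it is small. Hence the direct image of the constant Hodge module under $\mathcal F\to X^\ell\times\mathcal C_0$ is $\mathrm{IC}_I$, which is naturally $\mathfrak S_\ell$-equivariant.

On $I$ we have $\delta=\mathcal O(x)^{\boxtimes\ell}$. So $R^{\boxtimes\ell}\otimes\delta^{-1/n}$ is a flat line bundle of finite order on the preimage of $I$ in $\mathcal X^\ell\times\widetilde{\mathcal C}_0$. Define:

- $\mathcal K_0=\mathrm{IC}_I\otimes(R^{\boxtimes\ell}\otimes\delta^{-1/n})^d$, a kernel on $\mathcal C_0$;
- $\mathcal K_1$, the pullback of $\mathcal K_0$ along the smooth map $Y_1\to\mathcal C_0$;
- $\overline{\mathcal K}_k=j_{k*}\mathcal K_k$ and $\mathcal K_{k+1}=\operatorname{FL}(\overline{\mathcal K}_k)|_{Y_{k+1}}$, for $1\le k\le n-1$.

By Lemma 3 and (CD2), these are kernels.

**Lemma 4.** *All these kernels are exact.*

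*Proof.* The complex $\mathcal K_0*\mathbb V$ is a summand of the direct image of a flat bundle under a small map, so it lies in degree zero. The operation $*\mathbb V$ commutes with smooth pullback, with $j_{k*}$ and with $\operatorname{FL}$. Each of these preserves modules in degree zero; for $j_{k*}$ this is Lemma 3(a). ∎

### Cotangent stacks

The tangent complex of $Y_k^+$ at $(V,s)$ is $R\operatorname{Hom}(V/A_k,V)[1]$. By Serre duality,
$$T^*Y_k^+=\{(V,s,\theta):\ \theta:V\to(V/A_k)\otimes\omega\}.$$
Define $\rho:T^*Y_k^+\to T^*Y_{k+1}^+$ by
$$V'=\{(u,v)\in V\oplus(V\otimes\omega):\theta(u)=\bar v\},\qquad s'=(0,s),\qquad\theta'(u,v)=v.$$
Then $V'/A_{k+1}=V$ and $\theta's'=s$, and $\theta'$ induces $\theta$. These formulas invert $\rho$ on the locus where $\theta's'$ is injective. So $\rho$ is an open embedding onto that locus.

**Lemma 5.** *At points of $T^*Y_k$ where $V$ is locally free, $\lambda:T^*\mathcal E_k\to T^*\mathcal E_k^\vee$ agrees with $\rho$.*

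*Proof.* By its coordinate formula, $\lambda$ sends a covector $\theta$ at $(V,s)$ to a covector $\theta'$ at $(V,\varepsilon)$ exactly when $\theta'-\theta=d\langle s,\varepsilon\rangle$ on $\mathcal E_k\times_{\mathcal C_k}\mathcal E_k^\vee$.

Let $(V',s',\theta')=\rho(V,s,\theta)$. Choose a $C^\infty$ splitting $V'=A_{k+1}\oplus V$, with extension form $\varepsilon$. Then $\theta'=(s,\Theta)$, where $\Theta$ lifts $\theta$ and $\bar\partial\Theta=s\varepsilon$.

A tangent vector to the fibre product is a variation $(\dot a,\dot s,\dot\varepsilon)$ of $(\bar\partial_V,s,\varepsilon)$. The Serre pairings with $\theta$ and $\theta'$ are respectively
$$\int_X\big(\operatorname{tr}(\Theta\dot a)-\varepsilon\dot s\big),\qquad\int_X\big(\operatorname{tr}(\Theta\dot a)+\dot\varepsilon s\big).$$
Their difference is the variation of $\int_X\varepsilon s$. ∎

The part of $Y_1^+$ where $V$ is invertible and $\operatorname{div}s$ is reduced is the space of reduced divisors of degree $\ell$ on $X$. Its cotangent bundle is
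$$\Omega=\{Z\in S^{(\ell)}:\pi(Z)\text{ consists of }\ell\text{ distinct points}\}.$$
We normalize the Serre trace so that the covector $Z$ is induced by the Higgs field of $\pi_*\mathcal O_Z$. Through $\rho^{k-1}$ we regard $\Omega$ as an open substack of every $T^*Y_k^+$.

Let $G^{(\ell)}$ be the descent of $G^{\boxtimes\ell}$ to $M\times\Omega$. On any chart of $Y_k$, over $\Omega$, we have
$$Q(\mathcal K_k)\cong G^{(\ell)}\otimes(\text{a line bundle pulled back from }U\times_{Y_k^+}\Omega).\tag{4}$$
To see this, note that over $\Omega$ the sheaf $\operatorname{gr}\mathcal K_1$ is an equivariant line bundle on the conormal bundle of the graph of $X^\ell\to X^{(\ell)}$. This conormal bundle is the $\mathfrak S_\ell$-torsor of orderings of $Z$. By (CD2) and Lemma 5, the same description holds for every $\operatorname{gr}\mathcal K_k$. The torsor is flat over $S^\ell$, and (4) follows by descent.

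For a reduced spectral curve $C$, let $\Lambda_C\subset\Omega$ consist of the $Z\subset C$ such that $C\to X$ is étale over $\pi(Z)$.

**Lemma 6.** *For $Z\in\Lambda_C$, the point $\rho^{n-1}(Z)$ is $(\pi_*\mathcal O_C(Z),\,s,\,\varphi\bmod s)$, where $s$ is the canonical section and $\varphi$ is the Higgs field.*

*Proof.* We have $\pi_*\mathcal O_C=A_n\oplus\dots\oplus A_1$, with summands generated by $s,\varphi s,\dots,\varphi^{n-1}s$. Put
$$V_k=\pi_*\mathcal O_C(Z)/(A_n\oplus\dots\oplus A_{k+1}).$$
Then $A_k\subset V_k$, and $\varphi$ induces $\theta_k:V_k\to V_{k-1}\otimes\omega$. By the description of its inverse, $\rho$ takes each of these triples to the next.

The sheaf $V_1$ is invertible. Torsion at $\pi(z)$, for $z\in Z$, would give a nonzero polynomial of degree at most $n-2$ vanishing at the other $n-1$ points of the fibre. Finally, $V_0\cong\pi_*\mathcal O_Z$ with its Higgs field. So the triple for $k=1$ is $Z$. ∎

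## 5. The Poincaré sheaf is Cohen–Macaulay

In the next three statements, $E\in M$ has a smooth spectral curve $C$, with characteristic polynomial $p_C$.

**Lemma 7.** *For $1\le k\le n-1$, the closure of $\Lambda_C\cap T^*Y_k$ in $T^*\mathcal E_k$ has no point over $\partial_k$.*

*Proof.* Transport the question by $\lambda$, using Lemma 5. Take a point $(V_{k+1},s_{k+1},\theta_{k+1})$ of $T^*\mathcal E_k^\vee$ over the local ring of a smooth curve, with uniformizer $\varpi$ and generic point in $\Lambda_C$. Its image in $\mathcal E_k$ is $(V_k,\theta_{k+1}s_{k+1})$. We must show that this section is injective on the special fibre.

Applying $\rho$ repeatedly gives a flat family $(V_n,s,\theta_n)$ and a surjection $V_n\to V_k$. For any local lift $\varphi_0$ of $\theta_n$ to a Higgs field, the kernel of this surjection is generated by $s,\varphi_0s,\dots,\varphi_0^{n-k-1}s$. The section in question is the image of $\varphi_0^{n-k}s$.

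By Lemma 6, on the generic fibre $\theta_n$ lifts to a Higgs field $\varphi$ with characteristic polynomial $p_C$. We claim that $\varphi$ extends over the special fibre.

If not, let $a>0$ be minimal such that $\varpi^a\varphi$ extends. Since $\theta_n$ extends, the reduction of $\varpi^a\varphi$ is $s\psi$ for a nonzero map $\psi:V_n|_{\varpi=0}\to\omega$.

Work in the local ring $\mathcal O$ of the generic point of the special fibre, with $\omega$ trivialized. There $\varphi=\varphi_0+\varpi^{-a}s\tilde\psi$, where $\tilde\psi$ lifts $\psi$. The determinant formula for a rank one perturbation gives
$$p_C(y)=\det(y-\varphi_0)\Big(1-\varpi^{-a}\sum_{i\ge0}\tilde\psi(\varphi_0^is)\,y^{-i-1}\Big).$$
Both polynomials are monic with coefficients in $\mathcal O$. Hence $\psi(\varphi_0^is)=0$ for all $i$. So $\psi$ factors through the special fibre of $V_k$. This contradicts $\operatorname{Hom}(V_k,\omega)=0$ and proves the claim.

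On the special fibre, $\varphi$ has the irreducible characteristic polynomial $p_C$. So $s$ is a cyclic vector at the generic point of $X$. Therefore $\varphi^{n-k}s$ has generically nonzero image in $V_k$. ∎

**Lemma 8.** *No component of $\operatorname{Supp}Q(\mathcal K_0,E)$ lies over the locus of torsion sheaves with non-reduced divisor.*

*Proof.* The stack $T^*\mathcal C_0$ parametrizes sheaves $\mathcal T$ of length $\ell$ on $S$. Suppose a covector $(-z_1,\dots,-z_\ell;\mathcal T)$ on $X^\ell\times\mathcal C_0$ pulls back to zero at a point of $\mathcal F$. Then the Higgs field preserves the flag, with successive eigenvalues $z_i$. So on $\operatorname{Supp}\operatorname{gr}\mathcal K_0$, the cycle of $\mathcal T$ is $\sum z_i$.

Consequently $Q(\mathcal K_0,E)$ is supported on sheaves $\mathcal T$ that lie set-theoretically on $C$. Its germ at $\mathcal T$ depends only on the analytic germs of $G$ along $\operatorname{Supp}\mathcal T$.

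By Lemmas 1 and 4, the support has pure dimension $\dim\mathcal C_0=0$ as a stack. The sheaves of a given positive length at a given point of $S$ form a stack of dimension $-1$ [Ba]. So, in each component of the support, the distinct points of $\operatorname{Supp}\mathcal T$ move independently on $C$. For general $\mathcal T$ they are unramified and have distinct images in $X$.

Near such a $\mathcal T$, we may therefore replace $X$ by a disjoint union of discs, trivialize the gerbes, and replace $E$ by a rank one Higgs bundle $(\mathcal O,df)$.

Let $\operatorname{tr}f$ be the function on $\mathcal C_0$ given by the trace of multiplication by $f$. The function $u=\sum f(x_i)-\operatorname{tr}f$ vanishes on $I$. By (S3), it induces a locally nilpotent operator $\bar u$ of degree $-1$ on $\operatorname{gr}\mathrm{IC}_I$. For a vector field $v$ with symbol $\xi_v$, we have $[\xi_v,\bar u]=v(u)$. Thus $\exp\bar u$ identifies $\operatorname{gr}\mathrm{IC}_I$ equivariantly with its translate by $du$.

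It follows that our sheaf is a translate, by $\pm d\operatorname{tr}f$, of the sheaf for $f=0$. By (S2) and smallness, the latter is
$$\operatorname{gr}\big((p_+\mathrm{IC}_I)^{\mathfrak S_\ell}\big)=\operatorname{gr}\mathcal O_U .$$
So near $\mathcal T$ the support is a section of $T^*U\to U$. It cannot lie over a proper closed subset of $U$. ∎

**Proposition 9.** *For $1\le k\le n$, the support of $Q(\mathcal K_k,E)$ is contained in the closure of $\Lambda_C$.*

*Proof.* The stack $Y_1$ is open in a vector bundle over $\mathcal C_0$. Over a torsion sheaf with reduced divisor, the general extension by $A_1$ is invertible. So the case $k=1$ follows from Lemma 8 and (4).

Assume the statement for some $k<n$. By Lemmas 1 and 4, $Q(\overline{\mathcal K}_k,E)$ is a sheaf. Its support lies in the union of two closed sets: the closure of $\Lambda_C\cap T^*Y_k$, and the preimage of $\partial_k$. These are disjoint by Lemma 7. So the part $D$ of the support over $\partial_k$ is open and closed in the support.

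If $D$ is nonempty, choose a point of $D$ with minimal torsion length, and take the chart of Lemma 3(c). In this chart $D$ lies over $U_0\times\{0\}$, contrary to Lemma 2. So $D$ is empty. The statement for $k+1$ follows from (CD2) and Lemma 5. ∎

**Proposition 10.** *The sheaf $P$ is maximal CM and flat over $M$ and $M'$.*

*Proof.* Let $U$ be an atlas of the locally free part of $\widetilde Y_n$. It is smooth over $\mathrm{Bun}_n$. So
$$H=U\times_{\mathrm{Bun}_n}T^*\mathrm{Bun}_n$$
is closed in $T^*U$. Its points carry a Higgs bundle and a nonzero section. Let $H^s$ be the open part where the Higgs bundle is stable. The map $H^s\to M'$ is smooth, and it is surjective by (3). Hence $W_U=M\times_BH^s$ is a smooth cover of $W$, and in particular it is normal.

The sheaf $Q=Q(\mathcal K_n)$ is CM and flat over $M$, so all its associated points dominate $M$. By Proposition 9 and Lemma 6, its support lies in $M\times_BH$.

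The same proposition shows that its generic points lie over $\Omega$ and over smooth spectral curves. There, by (4), $Q$ is a line bundle on the reduced incidence scheme defined by $Z\subset C$. As $Q$ has no embedded points, it is annihilated by the ideal of its reduced support. So it restricts to a CM module on $W_U$.

Let $H^\circ\subset H^s$ be the open set where the curve $C$ is reduced, $F$ is invertible, and the section has divisor $Z\in\Lambda_C$. It is dense in the fibre over every reduced curve. Indeed, line bundles are dense by (H2). By (3), a general section does not vanish on the finitely many non-étale fibres. Also by (3), a double zero, or two zeros in one fibre, imposes two conditions at each point of a one-dimensional family.

By (4) and Lemma 6, on $M\times_BH^\circ$ the sheaf $Q$ equals
$$\bigotimes_{z\in Z}G_z=\langle G,\mathcal O_C(Z)\rangle$$
up to a line bundle from $H^\circ$. Thus $Q$ and the pullback of $P$ are rank one reflexive sheaves on $W_U$ that agree over $H^\circ$, up to a line bundle which extends to the smooth variety $H^s$.

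By (2) and the density just proved, every prime divisor $D\subset H^s\setminus H^\circ$ dominates $B$. Since $M\to B$ is flat with geometrically integral generic fibre, $M\times_BD$ is a prime Cartier divisor of $W_U$. So the two reflexive sheaves differ by a line bundle on $W_U$. Hence $P$ is maximal CM.

The projections from $W$ to the smooth varieties $M$ and $M'$ are equidimensional, so $P$ is flat over both. ∎

## 6. Proof of Theorem A

The complete intersection $W$ has trivial dualizing sheaf, and $P^\vee$ is also maximal CM. By duality, the functor $\Phi^\dagger$ with kernel $P^\vee[N]$ is both left and right adjoint to $\Phi$. These adjunctions hold at the level of kernels, since all supports are proper over both factors.

Let $\Psi\in D^b(M\times M)$ be the kernel of $\Phi^\dagger\Phi$. It is supported on $M\times_BM$. We must show that the unit $\mathcal O_\Delta\to\Psi$ is an isomorphism. All arguments below apply equally to $\Phi\Phi^\dagger$, with $P^\vee$ in place of $P$.

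For reduced $C_\beta$, the restriction of $P$ to the fibre is maximal CM and agrees with $P_\beta$ outside codimension two. So it equals $P_\beta$. By (H2), the unit is an isomorphism on every skyscraper sheaf over $\beta$. Therefore
$$\mathcal O_\Delta\to\Psi\ \text{ is an isomorphism over }B\setminus B^{nr}.\tag{5}$$

**Lemma 11.** $\dim\operatorname{Supp}\Psi\le2N$.

*Proof.* Write $C_\beta=\sum m_iC_i$, with normalizations $\nu_i:\widetilde C_i\to C_i$, and let $a=\sum g(\widetilde C_i)$. By (H3), the locus in $B$ with a given value of $a$ has dimension at most $a$. So it suffices to prove the following: for $G_0\in M_\beta$, the support $D$ of $\mathcal A=\Phi^\dagger\Phi(\mathcal O_{G_0})$ has dimension at most $N-a$.

*Step 1: invariance of $\mathcal A$.* Let $J=\operatorname{Pic}^0(C_\beta)$. It acts on $M_\beta$ and surjects onto $\prod\operatorname{Pic}^0(\widetilde C_i)$. Any $L\in J$ extends to a section of the relative $\operatorname{Pic}^0$ over an étale neighbourhood of $\beta$. Over this neighbourhood, put
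$$P_L=\det R\Gamma(G\otimes L)\otimes\det R\Gamma(G)^{-1}.$$

By bilinearity of (1) and reflexivity, translation by $L$ on $M'$ changes $P$ by $P_L$ and a line bundle from $M'$. So $\Phi(-\otimes P_L)$ is $\Phi$ followed by an autoequivalence. It follows that $\mathcal A\otimes P_L\cong\mathcal A$.

Let $\Sigma\to D$ be a map from a smooth connected projective curve. Some cohomology sheaf of $\mathcal A$ pulls back to a sheaf of rank $r>0$ on $\Sigma$. Taking determinants shows that $P_L^r|_\Sigma$ is trivial for all $L\in J$. Since $J$ is connected, $P_L|_\Sigma$ is trivial for all $L\in J$.

*Step 2: eigenbundles.* Let $\Sigma\to M_\beta$ be any map from a smooth connected curve. On $\widetilde C_i\times\Sigma$, let $\mathcal L_i$ be the determinant of the generalized eigensheaf $\ker(\varphi-y)^n$, where $y$ is the tautological eigenvalue. It defines a map $b_i:\Sigma\to\operatorname{Pic}(\widetilde C_i)$.

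For general $z\in\widetilde C_i$, let $D_z$ be the connected component through $z$ of the fibre of $C_\beta\to X$. This is a Cartier divisor of length $m_i$, and $\mathcal L_i|_{z\times\Sigma}=\det(G|_{D_z})$. There are two consequences.

First, $b_i$ is constant if $\Sigma$ maps into $D$. Indeed, complete $\Sigma$ and apply Step 1 to $L=\mathcal O(D_z-D_{z'})$. This shows that $\mathcal L_i|_{z\times\Sigma}$ is independent of $z$. By the seesaw principle, $\mathcal L_i$ is an external product.

Second, replacing the family $G_t$ by $G_t\otimes L_t$ changes $b_i(t)$ by $m_i\nu_i^*L_t$ plus a constant. Over the open set of general $z$, this follows by filtering $G|_{D_z}$ by powers of the ideal of $z$. The finitely many omitted divisors $\{z\}\times\Sigma$ contribute only a constant.

*Step 3: counting dimensions.* Consider the action map $J\times D\to M_\beta$. By Step 2, all $\nu_i^*L$ are constant along any curve in one of its fibres. Each fibre also injects into $J$. So the fibres have dimension at most $\dim J-a$. Hence $\dim D\le N-a$. ∎

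**Lemma 12.** *We have $\Psi=\mathcal O_\Delta\oplus\Psi_1$, where the first summand is given by the unit. The object $\Psi_1$ is zero or a CM sheaf of pure dimension $2N$ supported over $B^{nr}$. Moreover $\operatorname{Ext}^i(\mathcal O_\Delta,\Psi_1)=0$ for $i\le2$.*

*Proof.* The derived fibres of $\Psi$ are the complexes $R\operatorname{Hom}_{M'}(P_{G'},P_G)[2N]$. Here $P_G$ and $P_{G'}$ are sheaves with proper support, so these complexes lie in degrees $[-2N,0]$.

Thus $\Psi$ is locally a complex of free modules in those degrees. Its support has codimension at least $2N$ by Lemma 11. By the acyclicity lemma, $\Psi$ is a CM sheaf of pure dimension $2N$.

By (5), the components of its support other than $\Delta$ lie over $B^{nr}$. By (2), they meet $\Delta$ in dimension at most $2N-3$. A CM sheaf is the direct image of its restriction to the complement of a subset of codimension at least two in its support. Hence $\Psi$ splits into a part on $\Delta$ and a part $\Psi_1$ on the other components. For the same reason, (5) identifies the first part with $\mathcal O_\Delta$.

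Finally, $\Psi_1$ has depth at least three along $\Delta$, which gives the vanishing. ∎

To remove $\Psi_1$, we transport a first-order deformation through $\Phi$, as in [T0], and obstruct it by a semiregularity computation, as in [BF].

Let $\kappa\in H^1(M,\Omega^1_M)$ be the class of an ample line bundle. Define $\eta\in H^1(M,T_M)$ by $\iota_\eta\sigma=\kappa$. Contracting the universal Atiyah class with $\eta$ gives an element of $\operatorname{Ext}^2(\mathcal O_\Delta,\mathcal O_\Delta)$. It induces natural maps $\eta_{\mathcal A}:\mathcal A\to\mathcal A[2]$ for $\mathcal A\in D_{qc}(M)$.

**Lemma 13.** *If $\eta_{\mathcal A}=0$, then $\eta_{\Phi^\dagger\Phi\mathcal A}=0$.*

*Proof.* Let $\Psi'$ be the kernel of $\Phi\Phi^\dagger$, and let $\Delta'$ be the diagonal of $M'$. Adjunction and Lemma 12 on $M'$ give
$$\operatorname{Ext}^2_{M\times M'}(P,P)=\operatorname{Ext}^2(\mathcal O_{\Delta'},\Psi')=\operatorname{Ext}^2(\mathcal O_{\Delta'},\mathcal O_{\Delta'}).$$
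So the action of $\eta$ on $P$ equals the action of some class $\eta'$ on $M'$. That is, $\Phi(\eta_{\mathcal A})=\eta'_{\Phi\mathcal A}$ for all $\mathcal A$.

For any $\mathcal B$, the maps $\eta_{\Phi^\dagger\mathcal B}$ and $\Phi^\dagger(\eta'_{\mathcal B})$ are then equal. Indeed, both are adjoint to the composite of the counit with $\eta'_{\mathcal B}$. Hence $\eta_{\Phi^\dagger\Phi\mathcal A}=\Phi^\dagger\Phi(\eta_{\mathcal A})$. ∎

**Lemma 14.** *If $\mathcal A$ is a coherent sheaf on $M$ with proper support of dimension $r\ge1$, then $\eta_{\mathcal A}\ne0$.*

*Proof.* Let $\mathrm{at}$ be the Atiyah class of $\mathcal A$, and put $c=2N-r$. Contraction $\iota_\eta$ is a derivation of the algebra $\bigoplus\operatorname{Ext}^q(\mathcal A,\mathcal A\otimes\Omega^p_M)$. Suppose $\iota_\eta\mathrm{at}=0$.

The product $\sigma\kappa^{r-1}\mathrm{at}^c$ has form degree $2N+1$, so it vanishes. Applying $\iota_\eta$ gives
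$$\big(\kappa^r\pm(r-1)\sigma\kappa^{r-2}\iota_\eta\kappa\big)\,\mathrm{at}^c=0 .$$

Now take the Serre trace, which is defined because the support is proper. Up to a nonzero constant, the trace of $\mathrm{at}^c$ is the leading term of the Chern character with supports. This is the class of the $r$-dimensional cycle $\sum a_i[D_i]$ of $\mathcal A$, where $a_i>0$. With $\widetilde D_i$ a resolution of $D_i$, we obtain
$$\sum_ia_i\int_{\widetilde D_i}\big(\kappa^r\pm(r-1)\sigma\kappa^{r-2}\iota_\eta\kappa\big)=0.$$

The exact holomorphic form $\sigma$ pulls back to zero on the smooth projective variety $\widetilde D_i$. So $\sum a_i\int_{\widetilde D_i}\kappa^r=0$, which contradicts ampleness. ∎

*End of the proof of Theorem A.* Suppose $\Psi_1\neq0$. The first projection of its support is a closed subset $Y\subset M$ lying over $B^{nr}$. Take a general point $G_0$ of a component of $Y$, and let $r\geq 3$ be the codimension of that component. Since $\Psi_1$ has dimension $2N$, the fibre of its support over $G_0$ has dimension $r$.

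Choose an affine neighbourhood $i:U\to M$ of $G_0$ and $2N-r$ functions on $U$ whose common zero set meets $Y$ only in $G_0$. Let $\mathcal A$ be the direct image under $i$ of their Koszul complex. The class $\eta$ vanishes on the affine set $U$, and $Ri_*$ is fully faithful. So $\eta_{\mathcal A}=0$.

These functions cut the dimension of the CM sheaf $\Psi_1|_{U\times M}$ from $2N$ to $r$, so they form a regular sequence on it. Therefore the transform of $\mathcal A$ by $\Psi_1$ is a coherent sheaf with proper support of dimension $r$. It is a direct summand of $\Phi^\dagger\Phi\mathcal A$, so $\eta$ vanishes on it by Lemma 13. This contradicts Lemma 14.

Thus $\Psi=\mathcal O_\Delta$. Symmetrically $\Psi'=\mathcal O_{\Delta'}$, and $\Phi$ is an equivalence.

Finally, $P$ and $P^\vee$ are flat over both factors, and the factors are flat over $B$. So the two convolutions can be computed over $B$, and they commute with base change $B'\to B$. Flatness also shows that the base-changed functors preserve bounded coherent complexes. ∎

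## 7. Proof of Theorem B

We compare with the $\mathrm{GL}_n$ transform, following the strategy of [FHR, GS]. Put $w=d+n(n-1)(g-1)$. This is the degree of $G$ and of
$$\operatorname{Nm}G=\det E\otimes\omega^{n(n-1)/2}.$$
Different choices of determinant give isomorphic spaces over $B_0$. So we may assume that $\check M$ is defined by $\operatorname{Nm}G\cong\mathcal O(wx)$.

**The twist.** Let $\mathcal M'\to M'$ be the $\mathbb G_m$-gerbe of stable Higgs bundles, and let $\check{\mathcal M}'$ be the preimage of $\check M'$. View $J_X=\operatorname{Pic}^0(X)$ as the group of degree zero line bundles rigidified at $x$. It acts on $\mathcal M'$ by tensor product.

The fibre at $x$ of the tautological bundle is equivariant of weight one. So $\alpha^w$-twisted sheaves on $[\check M'/\Gamma]$ are the $\Gamma$-equivariant sheaves of weight $w$ on $\check{\mathcal M}'$. Also $\alpha^w=\alpha^d$, because $\alpha^n$ is trivial.

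Define $P$ on $M\times_B\mathcal M'$ using the tautological sheaf $F$. It has weight $w$, and it differs from the earlier $P$ by a line bundle from $\mathcal M'$. Write a subscript $0$ for base change to $B_0$. Theorem A gives an equivalence
$$\Phi_0:D^b(M_0)\to D^b(\mathcal M'_0)_w .$$

**The kernel.** Bilinearity and the projection formula for the Deligne pairing give
$$\langle G,F\otimes\pi^*L\rangle\cong\langle G,F\rangle\otimes\langle\operatorname{Nm}G,L\rangle_X,\tag{6}$$
compatibly with products of $L\in J_X$. By reflexivity, this isomorphism and its compatibility extend to $P$.

Over $\check M$, the last factor of (6) is $L_x^w$, which is trivialized by the rigidification. So $P|_{\check M\times\mathcal M'_0}$ is $J_X$-equivariant. It descends along
$$q:\mathcal M'_0\to[\mathcal M'_0/J_X]=[\check{\mathcal M}'/\Gamma]$$
to a kernel $\check P$, which is the restriction of $P$ with a $\Gamma$-equivariant structure.

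Since $P$ is flat over $M$ with CM fibres, $\check P$ is maximal CM on the fibre product over $B_0$. It is therefore flat over both factors. Its transform $\check\Phi$ has left and right adjoints. For the inclusion $i:\check M\to M_0$ we have
$$\Phi_0\circ i_*\cong q^*\circ\check\Phi.\tag{7}$$

The action map $\mu:J_X\times\check{\mathcal M}'\to\mathcal M'_0$ is a $\Gamma$-torsor, and translations act trivially on $H^*(J_X,\mathcal O)$. The Künneth formula gives
$$\operatorname{Ext}^*(q^*\mathcal B_1,q^*\mathcal B_2)=H^*(J_X,\mathcal O)\otimes\operatorname{Ext}^*(\mathcal B_1,\mathcal B_2).\tag{8}$$

**Full faithfulness.** For $G,G'\in\check M$, consider the map
$$\operatorname{Ext}^*_{\check M}(\mathcal O_G,\mathcal O_{G'})\to\operatorname{Ext}^*(\check\Phi\mathcal O_G,\check\Phi\mathcal O_{G'}).$$
If $G\ne G'$, both sides vanish, by (7) and (8).

If $G=G'$, the map is injective by (7), because $i_*$ induces the inclusion $\bigwedge T_G\check M\subset\bigwedge T_GM_0$. By (7) and (8), the target has total dimension $2^{\dim M_0-g}=2^{\dim\check M}$. So the map is bijective.

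An exact functor with both adjoints that is bijective on all Ext groups between members of a spanning class is fully faithful [Br, Theorem 2.3]. Skyscraper sheaves form a spanning class, so $\check\Phi$ is fully faithful.

**Essential surjectivity.** Suppose the right adjoint of $\check\Phi$ kills $\mathcal B$. For $G\in\check M$, (7) and (8) give $\operatorname{Ext}^*(P_G,q^*\mathcal B)=0$.

For $G\in M_0\setminus\check M$, formula (6) shows that $\mu^*P_G$ is an external product whose first factor is the nontrivial line bundle $\langle\operatorname{Nm}G,-\rangle_X\in\operatorname{Pic}^0(J_X)$. This line bundle has no cohomology, and $\mu^*q^*\mathcal B=\mathcal O\boxtimes\mathcal B$. So again $\operatorname{Ext}^*(P_G,q^*\mathcal B)=0$.

Since $\Phi_0$ is an equivalence, $q^*\mathcal B=0$, and hence $\mathcal B=0$. Thus $\check\Phi$ is an equivalence.

Its inverse has kernel $\check P^\vee$, up to a shift and a line bundle. Both kernels are flat over both factors. The base change argument at the end of §6 now gives the equivalence on every fibre. ∎
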